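\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corol}[lemma]{Corollary}
\newtheorem{conj}[lemma]{Conjecture}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}

\title{Absolute monotonicity of gamma-polynomials of flag spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any flag $\F$-homology sphere $\Theta$, we show that $\gamma(\Theta)$ and all of its derivatives are non negative to the right of its largest real zero. Equivalently, if this zero is $-1/\beta$, then $\gamma(\Theta)$ is a convex combination of the polynomials $(1+\beta t)^j$. This strengthens Gal's conjecture, and gives sharp upper and lower bounds for the ratios of consecutive entries of the $\gamma$-vector. It also proves an averaged form of a conjecture of Nevo and Petersen: for each integer $c\ge1$, the convex hull of the $\gamma$-vectors with $\beta\le c$ is a simplex, whose vertices are $f$-vectors of complete multipartite complexes and are attained by edge subdivisions of the cross polytope.
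\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the face enumeration of flag spheres. Nevo and Petersen proposed that the $\gamma$-vector of a flag sphere should behave like the $f$-vector of a flag complex. We prove, in every dimension, a sharp positivity property that is predicted by this proposal. Homology spheres are taken over $\F$ throughout, so all triangulations of spheres are included.

For a $(d-1)$-dimensional simplicial complex $\Theta$, the \emph{$f$-polynomial} and \emph{$h$-polynomial} are
$$f(\Theta)(t):=\sum_{F\in\Theta}t^{|F|},\qquad h(\Theta)(t):=(1-t)^df(\Theta)\Big(\frac{t}{1-t}\Big).$$
If $\Theta$ is a homology sphere, the Dehn--Sommerville relations allow us to write
$$h(\Theta)(t)=\sum_{i=0}^{\lfloor d/2\rfloor}\gamma_it^i(1+t)^{d-2i},$$
and the \emph{$\gamma$-polynomial} is $\gamma(\Theta)(t):=\sum_i\gamma_it^i$. Gal conjectured

\begin{conj}\label{galconj}
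\cite[Conjecture 2.1.7]{gal}. The $\gamma$-polynomial of a flag homology sphere has non negative coefficients.
\end{conj}

For even $d$, the inequality $\gamma_{d/2}\ge0$ is the Charney--Davis conjecture \cite{cd}. Conjecture \ref{galconj} has been established in the following cases, among others (see \cite{nz} for a recent account):
\begin{itemize}
\item $\Theta$ has dimension at most four \cite{do,gal},
\item $\Theta$ is the order complex of a Gorenstein* poset \cite{karu},
\item $\Theta$ is obtained from the boundary $\Sigma_{d-1}$ of the cross polytope by edge subdivisions \cite{vol}.
\end{itemize}
Nevo and Petersen asked for much more.

\begin{conj}\label{npconj}
\cite[Conjecture 6.3 and Problem 6.4]{np}. The $\gamma$-polynomial of a flag homology sphere is the $f$-polynomial of a balanced simplicial complex, and possibly of a flag simplicial complex.
\end{conj}

Aisbett \cite{ai} proved the flag version for edge subdivisions of $\Sigma_{d-1}$. Now the $f$-polynomial of a flag complex has a positivity property that goes well beyond having non negative coefficients. By a theorem of Shearer \cite{sh,ss}, its Taylor coefficients stay non negative as the centre of expansion moves left, all the way to the first zero. Our main result is that $\gamma$-polynomials share this property.

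\begin{thm}\label{introthm}
Let $\Theta$ be a flag homology sphere, and let $a\ge0$ be such that $\gamma(\Theta)$ has no zero in the interval $(-a,0]$. Then all coefficients of $\gamma(\Theta)(t-a)$ are non negative.
\end{thm}

The case $a=0$ is Conjecture \ref{galconj}. The range of $a$ is best possible for every $\Theta$, since a non zero polynomial with non negative coefficients has no positive zero.

If $\gamma(\Theta)$ has degree $s\ge1$, then it has a real zero. Write the largest one as $-1/\beta$. Theorem \ref{introthm} says that
$$\gamma(\Theta)(t)=\sum_{j=1}^s\lambda_j(1+\beta t)^j,\qquad \lambda_j\ge0,\quad\sum_j\lambda_j=1.$$
It follows that $\gamma_0,\dots,\gamma_s$ are positive, and that for $1\le k\le s$,
$$\frac{k\gamma_k}{\gamma_{k-1}}-\beta\ \le\ \frac{(k+1)\gamma_{k+1}}{\gamma_k}\ \le\ (s-k)\beta .$$
Both bounds are attained by joins of cycles of equal length. The lower bound is an analogue of the Moon--Moser inequalities for cliques \cite{mm}. We also find all the linear inequalities that hold for $\gamma$-vectors under an integer bound on $\beta$ (Corollary \ref{hull}).

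We do not prove Conjecture \ref{npconj}. We show that $\gamma(\Theta)$ is an average of $f$-polynomials of balanced flag complexes, and this does not imply the Frankl--F\"uredi--Kalai inequalities. We also do not treat complexes that are homology spheres only over fields of characteristic other than $2$.

The proof builds a graded module whose Betti numbers encode $\gamma(\Theta)(t-a)$. It has three ingredients.

The first is the Singer conjecture for right-angled Coxeter groups, which we prove in Proposition \ref{singer}. This is the route to the Charney--Davis conjecture that Davis and Okun \cite{do} carried out in low dimensions. Avramidi, Okun and Schreve reduced its mod $2$ version to minimal triangulations \cite{aos3}, and showed that the mod $p$ version fails for odd $p$ \cite{aos1}. Our use of squares in characteristic $2$ was suggested by the anisotropy theorem of Papadakis and Petrotou \cite{pp} and by the use of the van Kampen obstruction in \cite{ados}.

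The second ingredient is Dymara's computation of weighted $L^2$-homology for small weights \cite{dy,ddjo}. The third is the method of Eisenbud and Schreyer \cite{es} for proving the Boij--S\"oderberg inequalities. We prove the forms of these two that we need.

The paper is arranged as follows. Section 2 recalls standard definitions. Section 3 contains the vanishing results. Section 4 proves the main theorem. Section 5 derives the consequences above and compares them with the case of edge subdivisions.

\section{Definitions}

A simplicial complex $\Theta$ with vertex set $V_\Theta$ is \emph{flag} if each set of pairwise adjacent vertices is a face. The \emph{star} and \emph{link} of a face $F$ are
$$st(F):=\{G\in\Theta~|~F\cup G\in\Theta\},\qquad lk(F):=\{G\in st(F)~|~F\cap G=\emptyset\}.$$
In a flag complex both are induced subcomplexes. We call $\Theta$ a \emph{homology sphere} of dimension $d-1$ if for every face $F$, including $\emptyset$, the link $lk(F)$ has the $\F$-homology of a sphere of dimension $d-1-|F|$. For a homology sphere, the definition of $\gamma(\Theta)$ can be rewritten as
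\begin{equation}\label{fgamma}
f(\Theta)(x)=(1+2x)^d\,\gamma(\Theta)\Big(\frac14-\frac1{4(1+2x)^2}\Big).
\end{equation}
For any complex, the binomial theorem gives
\begin{equation}\label{taylor}
f(\Theta)(x+x')=\sum_{F\in\Theta}x^{|F|}f(lk(F))(x').
\end{equation}

Let $\Theta$ be flag. The \emph{right-angled Artin group} $A_\Theta$ is generated by the vertices, with adjacent vertices commuting. Adding the relations $v^2=1$ gives the \emph{right-angled Coxeter group} $W_\Theta$, with length function $\ell$. Its growth series satisfies
\begin{equation}\label{growth}
W_\Theta(q):=\sum_{w\in W_\Theta}q^{\ell(w)}=\frac{1}{f(\Theta)(-q/(1+q))}.
\end{equation}
The cube complex
$$P_\Theta:=\bigcup_{F\in\Theta}[0,1]^F\times\{0,1\}^{V_\Theta-F}$$
is aspherical. Its universal cover is the Davis complex of $W_\Theta$, and $G_\Theta:=\pi_1(P_\Theta)$ has finite index in $W_\Theta$. If $\Theta$ is a homology sphere of dimension $d-1$, then $P_\Theta$ is a closed $\F$-homology manifold of dimension $d$. See \cite{da} for these facts.

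Sending each edge in direction $v$ to the loop $v$ is a local isometry from $P_\Theta$ to the Salvetti complex. So $G_\Theta$ embeds in $A_\Theta$. In particular $G_\Theta$ is residually torsion-free nilpotent, since $A_\Theta$ is \cite{dk}.

A \emph{universal division ring of fractions} of a ring $R$ is a division ring containing $R$ and generated by it, over which each matrix over $R$ has rank at least its rank under any other homomorphism from $R$ to a division ring. It is unique if it exists. More generally, a division ring generated by a homomorphic image of $R$ is determined by the ranks of matrices over $R$ \cite{co}. We use the following results.

\begin{itemize}
\item[(D1)] If $G$ is residually torsion-free nilpotent and $K$ is a field, then $KG$ has a universal division ring of fractions $D_{KG}$. For $H\le G$, the division subring generated by $KH$ is $D_{KH}$ \cite{jz}.
\item[(D2)] The fundamental ring of a finite connected graph of division rings, formed by amalgamated products and HNN extensions, is a fir \cite{be,fs}. A fir has a universal division ring of fractions, obtained by universally inverting a set of square matrices \cite{co}.
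\item[(D3)] Let $X$ be a finite complex whose fundamental group $G$ is residually torsion-free nilpotent. Then $\dim H_i(X;D_{KG})$ is the infimum of $\dim_KH_i(X';K)/[X':X]$ over the finite covers $X'$. For $K=\mathbb{Q}$ this number is the $L^2$-Betti number $b_i^{(2)}(X)$ \cite{aos2}. Hence $b^{(2)}_i(X)\le\dim H_i(X;D_{\F G})$.
\end{itemize}

For a group $A$, let $\mathcal N(A)$ be its von Neumann algebra, with trace $\tr$, and let $\U$ be the algebra of affiliated operators \cite[Chapter 8]{lu}. By a \emph{finite module} we mean a finitely generated projective right $\U$-module. Kernels and cokernels of maps of finite modules are finite, and short exact sequences of finite modules split. There is an additive real valued dimension, positive on non zero finite modules, with $\dim\pi\U=\tr\pi$ for a projection $\pi$.

\begin{defn}
Let $\Lambda$ be a flag complex with ordered vertices. Let $e=(e_v)_{v\in V_\Lambda}$ be projections in $\mathcal N(A)$ such that $e_u$ and $e_v$ commute when $u$ and $v$ are adjacent. For a face $F$ put $e_F:=\prod_{v\in F}e_v$. If $\pi$ is a projection commuting with every $e_v$, define a chain complex by
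$$C_i(\Lambda;e,\pi):=\bigoplus_{F\in\Lambda,\ |F|=i}e_F\pi\,\U .$$
The differential is the alternating sum of the inclusions $e_F\pi\U\subseteq e_{F-v}\pi\U$. We write $C(\Lambda;e)$ when $\pi=1$.
\end{defn}

Note that $C(\Lambda;e,\pi)$ is a direct summand of $C(\Lambda;e)$.

\section{Vanishing of homology}

We begin with the step that needs characteristic $2$. Tensor products in the next three results are over $\F$ unless marked otherwise.

\begin{lemma}\label{square}
Let $V$ be a local system of $\F$-vector spaces on a simplicial complex $X$. If $H^q(X;V\otimes V)=0$ for all $q\le2j$, then $H^q(X;V)=0$ for all $q\le j$.
\end{lemma}

\begin{proof}
By induction we may assume that $H^q(X;V)=0$ for $q<j$. Let $T:=C^*(X;V\otimes V)$, let $\tau$ exchange the two tensor factors, and put $N:=1+\tau$. Then $N^2=0$, and $N$ commutes with the coboundary $\delta$. The map $v\mapsto v\otimes v$ induces an isomorphism of complexes from $C^*(X;V)$ to $\ker N/\operatorname{im}N$. For $z\in\ker N$ let $[z]$ be the corresponding cochain with values in $V$. The operator $\mathfrak d:=\delta+N$ on $T$ has square zero.

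Let $u\in C^j(X;V)$ be a cocycle. Steenrod's cup-$i$ products \cite{st}, formed equivariantly on the universal cover, give cochains $z_i:=u\smile_iu\in T^{2j-i}$ for $0\le i\le j$. They satisfy
$$\delta z_0=0,\qquad\delta z_i=Nz_{i-1},\qquad z_j(\sigma)=u(\sigma)\otimes u(\sigma).$$
Hence $z:=\sum_iz_i$ satisfies $\mathfrak dz=0$, and $[z_j]=u$.

The component of highest degree of a $\mathfrak d$-cocycle is a $\delta$-cocycle. If this degree is at most $2j$, the hypothesis lets us remove that component by adding a $\mathfrak d$-coboundary. Repeating this gives $z=\mathfrak dx$ for some $x=\sum_qx_q$ with $x_q\in T^q$.

Suppose that the lowest non zero component $x_q$ has $q<j-1$. As $z$ has no component of degree below $j$, we have $Nx_q=0$ and $\delta x_q=Nx_{q+1}$. So $[x_q]$ is a cocycle, and hence a coboundary. Thus $x_q=\delta x'+Nx''$ with $x'\in T^{q-1}$, $Nx'=0$ and $x''\in T^q$. Adding $\mathfrak d(x'+x'')$ to $x$ raises its lowest degree.

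We may therefore assume that $x_q=0$ for $q<j-1$. Then $Nx_{j-1}=0$ and $z_j=\delta x_{j-1}+Nx_j$, so $u=\delta[x_{j-1}]$.
\end{proof}

\begin{prop}\label{tor}
Let $\Lambda$ be any flag complex, and put $G:=G_\Lambda$ and $D:=D_{\F G}$. Then $\Tor_i^{\F G}(D,D)=0$ for all $i>0$.
\end{prop}

\begin{proof}
We use induction on the number of vertices. If there are none then $G$ is trivial. Otherwise choose a vertex $v$, and let $\Lambda-v$ be the subcomplex induced on the other vertices. The complex $P_\Lambda$ consists of two copies of $P_{\Lambda-v}$, joined by finitely many copies of $P_{lk(v)}\times[0,1]$. Since $lk(v)$ is induced, each attached copy of $P_{lk(v)}$ is a retract of $P_{\Lambda-v}$. So $G$ is the fundamental group of a finite graph of groups, with vertex groups $G_{\Lambda-v}$ and edge groups $G_{lk(v)}$.

For a subgroup $H\le G$ we have $\Tor^{\F H}_i(D,D)=H_i(H;D\otimes D)$, where $h$ acts by $x\otimes x'\mapsto xh^{-1}\otimes hx'$. By (D1), $D$ is a vector space over $D_{\F H}$ on each side. So by induction these groups vanish for $i>0$ when $H$ is a vertex or edge group. The Mayer--Vietoris sequence now proves the proposition for $i\ge2$.

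For $i=1$ we use a criterion of Bergman and Dicks \cite{bd}. Let $R$ be an $\F$-algebra generating a division ring $E$, so that $E\otimes_RE=E$. Put $\Omega_R:=\ker(R\otimes R\to R)$. There is an exact sequence
$$0\to\Tor_1^R(E,E)\to E\otimes_R\Omega_R\otimes_RE\to\Omega_E\to0.$$
Derivations of $R$ correspond to bimodule maps from $\Omega_R$. So $\Tor_1^R(E,E)=0$ if and only if every derivation from $R$ to an $E$-bimodule extends to $E$.

Let $\mathcal D$ be the fundamental ring of the graph of the division rings $D_{\F H}$, where $H$ runs over the vertex and edge groups. There are natural maps $\F G\to\mathcal D\to D$. By (D2), $\mathcal D$ has a universal division ring of fractions $D'$, and $D'$ is generated by the image of $\F G$. A matrix over $\F G$ has rank over $D'$ at least its rank over $D$, because $D'$ is universal for $\mathcal D$. The reverse inequality holds because $D$ is universal for $\F G$. Hence $D'=D$, and $D$ is obtained from $\mathcal D$ by universally inverting matrices.

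A derivation from $\F G$ to a $D$-bimodule $B$ is the same as a ring homomorphism $\phi$ from $\F G$ to the square zero extension $D\oplus B$ that lifts the inclusion. By induction and the criterion, $\phi$ extends to the division ring of each vertex group. A homomorphism defined on the division ring of an edge group $H$ is determined by its values on $\F H$. So these extensions respect the relations of $\mathcal D$, and $\phi$ extends to $\mathcal D$.

A matrix over $D\oplus B$ is invertible as soon as its image over $D$ is. Therefore $\phi$ extends to $D$, and the criterion gives $\Tor_1^{\F G}(D,D)=0$.
\end{proof}

\begin{prop}\label{singer}
If $\Lambda$ is a flag homology sphere of dimension $m-1$, then $b_i^{(2)}(P_\Lambda)=0$ unless $2i=m$.
\end{prop}

\begin{proof}
Keep the notation of Proposition \ref{tor}, and let $V$ be $D$ with $G$ acting by left multiplication. By uniqueness of $D$, the map $g\mapsto g^{-1}$ extends to an anti-automorphism of $D$. Applying it to the first factor identifies the diagonal module $V\otimes V$ with the module $D\otimes D$ in the last proof. So $H_i(P_\Lambda;V\otimes V)=0$ for $i>0$.

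By Poincar\'e duality, $H^q(P_\Lambda;V\otimes V)=0$ for $q<m$. Lemma \ref{square} then gives $H^j(P_\Lambda;V)=0$ for $2j<m$. The dimension of this space over $D$ equals $\dim H_j(P_\Lambda;D)$ by linear duality, and it equals $\dim H_{m-j}(P_\Lambda;D)$ by Poincar\'e duality. The result follows from (D3).
\end{proof}

For the rest of this section fix a flag complex $\Theta$ and a real number $0<y<1/2$. Put $A:=A_\Theta$ and $q:=y/(1-y)$. Each vertex $v$ generates a subalgebra $\mathcal N(\langle v\rangle)\cong L^\infty(S^1)$ of $\mathcal N(A)$. In it choose projections
$$p_v\le b_v,\qquad \tr p_v=y,\qquad\tr b_v=1/2,$$
and put $c_v:=b_v-p_v$. Elements belonging to adjacent vertices commute, and the trace is multiplicative on products over the vertices of a face.

Suppose that for each $v$ we are given $\eta_v\in\mathcal N(\langle v\rangle)$ with trace $0$ and $\ell^2$-norm $1$. For $w\in W_\Theta$ with reduced word $v_1\cdots v_k$, put $\eta_w:=\eta_{v_1}\cdots\eta_{v_k}$. Reduced words for $w$ differ by commutations, so this is well defined. The normal form theorem for $A$ shows that
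\begin{equation}\label{orth}
\text{the vectors }\eta_w\in\ell^2(A),\ w\in W_\Theta,\text{ are orthonormal.}
\end{equation}

\begin{prop}\label{bprop}
Let $\Lambda$ be an induced subcomplex of $\Theta$ that is a homology sphere of dimension $m-1$. Then $H_i(C(\Lambda;b,\pi))=0$ unless $2i=m$.
\end{prop}

\begin{proof}
We may take $\pi=1$. The involutions $1-2b_v$ satisfy the relations of $W_\Lambda$. By \eqref{orth}, they define a trace preserving embedding of $\mathcal N(W_\Lambda)$ in $\mathcal N(A)$, which sends $(1-v)/2$ to $b_v$.

The Davis complex has one orbit of cubes for each face $F$, and each $v\in F$ reverses the orientation of the corresponding cube. So $C(\Lambda;b)$ is its cellular chain complex with coefficients extended to $\U$. The homology therefore has dimensions $b_i^{(2)}(P_\Lambda)/[W_\Lambda:G_\Lambda]$, and Proposition \ref{singer} applies.
\end{proof}

\begin{prop}[Compare \cite{dy,ddjo}]\label{pprop}
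Suppose that the series $W_\Theta(q)$ converges. Then for every induced subcomplex $\Lambda$ of $\Theta$, we have $H_i(C(\Lambda;p,\pi))=0$ for $i>0$.
\end{prop}

\begin{proof}
We may take $\pi=1$. The dimension of $H_0$ is the trace of the projection $\rho$ onto the common kernel of the $p_v$, $v\in V_\Lambda$. We first compute this trace.

Put $\eta_v:=(y-p_v)/\sqrt{y(1-y)}$. The $\eta_w$ with $w\in W_\Lambda$ span the algebra generated by these $p_v$. By \eqref{orth} they are an orthonormal basis of its closure $\mathcal H\subseteq\ell^2(A)$. If $\ell(vw)>\ell(w)$, then the plane spanned by $\eta_w$ and $\eta_{vw}$ is invariant under $p_v$. The kernel of $p_v$ on this plane is spanned by $\eta_w+\sqrt q\,\eta_{vw}$. So the common kernel in $\mathcal H$ is the line spanned by
$$\zeta:=\sum_{w\in W_\Lambda}q^{\ell(w)/2}\eta_w ,$$
which has squared norm $W_\Lambda(q)<\infty$. By \eqref{growth},
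$$\dim H_0=\langle\rho1,1\rangle=1/W_\Lambda(q)=f(\Lambda)(-y).$$
This is also the Euler characteristic of $C(\Lambda;p)$.

Now use induction on the number of vertices. The quotient of $C(\Lambda;p)$ by $C(\Lambda-v;p)$ is $C(lk_\Lambda(v);p,p_v)$, shifted up by one degree. Hence $H_i(C(\Lambda;p))=0$ for $i\ge2$. Comparing Euler characteristics gives $\dim H_1=0$.
\end{proof}

\section{The main theorem}

In this section we prove the following form of Theorem \ref{introthm}.

\begin{thm}\label{bigthm}
Let $\Theta$ be a flag homology sphere of dimension $d-1$. If $a>0$ and $\gamma(\Theta)$ has no zero in $[-a,0]$, then $\gamma(\Theta)(t-a)$ has non negative coefficients.
\end{thm}

Theorem \ref{introthm} follows by taking limits in $a$, since $\gamma(\Theta)(0)=1$. The proof rests on Propositions \ref{pure} and \ref{bs}.

Choose $0<y<1/2$ such that
$$a=\frac{1-\kappa^2}{4\kappa^2},\qquad\text{where }\kappa:=1-2y.$$
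By \eqref{fgamma}, $f(\Theta)$ has no zero in $[-y,0]$. So the rational function \eqref{growth} has no pole in $[0,q]$, where $q=y/(1-y)$. Its Taylor coefficients are non negative, so by Pringsheim's theorem $W_\Theta(q)$ converges. We may therefore use Propositions \ref{bprop} and \ref{pprop} with this value of $y$.

For a face $F$, the projection $b_F$ commutes with $p_v$ for every vertex $v$ of $st(F)$. Define
$$M_F:=H_0(C(st(F);p,b_F))=b_F\U\Big/\sum_{v\in V_{st(F)}}p_vb_F\U ,$$
and put $M_F:=0$ if $F\subseteq V_\Theta$ is not a face. By Proposition \ref{pprop}, $C(st(F);p,b_F)$ is a resolution of $M_F$. Its Euler characteristic gives
\begin{equation}\label{dimM}
\dim M_F=(\kappa/2)^{|F|}f(lk(F))(-y).
\end{equation}
For $v\in F$, the inclusion $b_F\U\subseteq b_{F-v}\U$ induces a map $M_F\to M_{F-v}$. These maps commute with one another.

\begin{defn}
Let $S:=\C[x_v~|~v\in V_\Theta]$. Define a $\mathbb{Z}^{V_\Theta}$-graded module $M$ over $\U\otimes_\C S$ as follows. The component of degree $\alpha$ is zero if some $\alpha_v<-1$. Otherwise it is $M_F$, where $F=\{v~|~\alpha_v=-1\}$. On this component $x_v$ acts by the map $M_F\to M_{F-v}$ if $v\in F$, and by the identity if $v\notin F$.
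\end{defn}

Filtering by $|F|$ gives $M$ a finite filtration by submodules. Its quotients are direct sums of the modules
\begin{equation}\label{pieces}
M_F\otimes_\C S/(x_v~|~v\in F),\qquad\text{generated in total degree }-|F|.
\end{equation}
Put $T_i:=\Tor_i^S(M,\C)$ and $m_i:=\dim T_i$.

\begin{prop}\label{pure}
The module $T_i$ is finite and is concentrated in total degree $2i-d$.
\end{prop}

\begin{proof}
We compute $T_i$ with the Koszul complex, as in Hochster's formula. In a degree $\alpha$ with some $\alpha_v\ge1$, the variable $x_v$ acts bijectively between the relevant components, so this complex is exact. If some $\alpha_v<-1$, it is zero. In the remaining cases $\alpha$ is minus the indicator vector of a set $F$, and the Koszul complex has $i$th term
$$\bigoplus_{E\supseteq F,\ |E|=|F|+i}M_E .$$
We may assume that $F$ is a face.

Replace each $M_E$ by its resolution $C(st(E);p,b_E)$. We obtain a double complex with the same homology. It has a term $p_Gb_E\U$ in bidegree $(|E|-|F|,|G|)$ for each pair $(E,G)$ with $E\supseteq F$ and $E\cup G\in\Theta$. Both differentials are signed sums of inclusions.

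Fix $G\not\subseteq F$, and choose $v\in G-F$. For $v\notin E$, the pair $(E,G)$ occurs if and only if $(E\cup\{v\},G)$ does. The map between these two terms is the identity up to sign, because $p_vb_v=p_v$. So the row belonging to $G$ is exact. Hence the homology is unchanged if we pass to the subcomplex in which $G\subseteq F$.

On this subcomplex use the decomposition
$$b_F=\sum_{I\subseteq F}p_Ic_{F-I}$$
into orthogonal projections, each of which commutes with $b_u$ for all vertices $u$ of $lk(F)$. The summand belonging to $I$ involves only the sets $G\subseteq I$. It is the tensor product of $C(lk(F);b,p_Ic_{F-I})$ with the augmented chain complex of the simplex on $I$. So it is exact unless $I=\emptyset$.

Thus the component of $T_i$ in degree $\alpha$ is $H_i(C(lk(F);b,c_F))$. The link is an induced homology sphere of dimension $d-|F|-1$. By Proposition \ref{bprop}, this component vanishes unless $2i=d-|F|$. Its total degree is then $-|F|=2i-d$.
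\end{proof}

The next proposition is a case of the Boij--S\"oderberg inequalities, with coefficients in $\U$. The proof follows Eisenbud and Schreyer \cite{es}.

\begin{prop}\label{bs}
For every $k\ge0$,
$$\sum_{i\ge k}(-1)^{i-k}\binom ik m_i\ \ge\ 0.$$
\end{prop}

\begin{proof}
The graded components of $M$ are finite modules, and exact sequences of finite modules split. So the usual construction gives a minimal graded resolution of $M$. By Proposition \ref{pure}, its $i$th term is $T_i\otimes_\C S(d-2i)$.

Let $Y:=(\mathbb P^1_\C)^k$, with homogeneous coordinates $(s_j:t_j)$ for $0\le j<k$. Write $\cO(1)$ for $\cO(1,\dots,1)$. Choose distinct complex numbers $\theta_v$, and send $x_v$ to the section $\prod_j(s_j-\theta_vt_j)$ of $\cO(1)$. The resolution becomes a complex of quasi-coherent sheaves
$$\mathcal F_i:=T_i\otimes_\C\cO(d-2i)$$
on $Y$, with an action of $\U$.

At a common zero of the $x_v$ with $v\in F$, each $\theta_v$ must occur as one of the $k$ coordinates. So this zero locus is empty or has codimension $|F|$. Hence the Koszul complex of these sections has no higher homology. By the filtration \eqref{pieces}, we get $\Tor^S_i(M,\cO_{Y,z})=0$ for all $i>0$ and all $z\in Y$. So $\mathcal F$ is a resolution of a sheaf $\mathcal G$.

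Let $L$ be the line bundle of degree $2j-1-d$ on the $j$th factor. Then $\cO(d-2i)\otimes L$ has degree $2j-2i-1$ on that factor. If $i<k$, one of these degrees is $-1$, so all cohomology vanishes. If $i\ge k$, all of the degrees are at most $-3$. The only cohomology is then $H^k$, of dimension
$$\prod_{j=0}^{k-1}(2i-2j)=2^kk!\binom ik .$$

Consider the complex of finite modules $K_i:=H^k(Y,\mathcal F_i\otimes L)$. It is zero for $i<k$, and the hypercohomology spectral sequence gives $H_i(K)=H^{k-i}(Y,\mathcal G\otimes L)$. This vanishes for $i>k$. Therefore
$$2^kk!\sum_{i\ge k}(-1)^{i-k}\binom ikm_i=\dim H_k(K)\ge0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{bigthm}]
Let $n:=|V_\Theta|$. We compute $(1-t)^n$ times the Hilbert series of $M$ in two ways. By Proposition \ref{pure} it equals $\sum_i(-1)^im_it^{2i-d}$. By \eqref{pieces}, \eqref{dimM} and \eqref{taylor} it equals
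$$\sum_{F\in\Theta}\Big(\frac{\kappa(1-t)}{2t}\Big)^{|F|}f(lk(F))(-y)=f(\Theta)\Big(\frac{\kappa}{2t}-\frac12\Big).$$
By \eqref{fgamma}, the right hand side is
$$\Big(\frac\kappa t\Big)^d\gamma(\Theta)\Big(\frac14-\frac{t^2}{4\kappa^2}\Big)=\Big(\frac\kappa t\Big)^d\gamma(\Theta)\Big(\frac{1-t^2}{4\kappa^2}-a\Big).$$
Putting $u:=1-t^2$, we obtain
$$\kappa^d\,\gamma(\Theta)\Big(\frac u{4\kappa^2}-a\Big)=\sum_im_i(u-1)^i .$$
The coefficient of $u^k$ on the right is the sum in Proposition \ref{bs}, so it is non negative.
\end{proof}

\section{Comparison with edge subdivisions of the cross polytope}

Let $\Theta$ be a flag homology sphere, and let $s$ be the degree of $\gamma(\Theta)$. If $s=0$, put $\beta(\Theta):=0$.

If $s\ge1$, then $\gamma(\Theta)$ has a negative zero. Otherwise Theorem \ref{introthm} would apply for every $a$, whereas the coefficient $\gamma_{s-1}-sa\gamma_s$ of $t^{s-1}$ in $\gamma(\Theta)(t-a)$ is negative for large $a$. In this case define $\beta=\beta(\Theta)>0$ so that $-1/\beta$ is the largest real zero. (The existence of a real zero is due to Gal \cite{gal}.)

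\begin{corol}\label{ratios}
Suppose that $s\ge1$. Then there is a random variable $J$ with values in $\{1,\dots,s\}$ such that
$$\gamma(\Theta)(t)=\mathbb E\,(1+\beta t)^J .$$
The numbers $\gamma_0,\dots,\gamma_s$ are positive, and for $1\le k\le s$,
$$\frac{k\gamma_k}{\gamma_{k-1}}-\beta\ \le\ \frac{(k+1)\gamma_{k+1}}{\gamma_k}\ \le\ (s-k)\beta .$$
\end{corol}

\begin{proof}
Theorem \ref{introthm} with $a=1/\beta$ gives $\gamma(\Theta)=\sum_{j=0}^s\lambda_j(1+\beta t)^j$ with all $\lambda_j\ge0$. Evaluating at $-1/\beta$ and at $0$ gives $\lambda_0=0$ and $\sum_j\lambda_j=1$. Let $J$ take the value $j$ with probability $\lambda_j$.

Write $(J)_k:=J(J-1)\cdots(J-k+1)$. Then $k!\gamma_k=\beta^k\,\mathbb E(J)_k$. This is positive for $k\le s$, because $\lambda_s>0$. The upper bound follows from $(J)_{k+1}\le(s-k)(J)_k$.

For the lower bound, we have $(J)_{k+1}+(J)_k=(J)_{k-1}(J-k+1)^2$. So the Cauchy--Schwarz inequality gives
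$$\big(\mathbb E(J)_k\big)^2\le\mathbb E(J)_{k-1}\,\big(\mathbb E(J)_{k+1}+\mathbb E(J)_k\big),$$
which rearranges to the claim.
\end{proof}

Now let $c\ge1$ be an integer. For $0\le j\le\lfloor d/2\rfloor$, let $\Theta_{c,j}$ be the join of $j$ cycles of length $c+4$ and $d-2j$ pairs of points. It is obtained from $\Sigma_{d-1}$ by $jc$ edge subdivisions. Its $\gamma$-polynomial is $(1+ct)^j$, which is the $f$-polynomial of the complete $j$-partite complex with parts of size $c$. For $j\ge1$, both bounds in Corollary \ref{ratios} are equalities for $\Theta_{c,j}$.

\begin{corol}\label{hull}
Fix $d$ and an integer $c\ge1$. The convex hull of the $\gamma$-polynomials of the $(d-1)$-dimensional flag homology spheres $\Theta$ with $\beta(\Theta)\le c$ is the simplex with vertices
$$\gamma(\Theta_{c,j})=(1+ct)^j,\qquad0\le j\le\lfloor d/2\rfloor .$$
\end{corol}

\begin{proof}
Theorem \ref{introthm} with $a=1/c$ shows that each such $\gamma(\Theta)$ is a non negative combination of these polynomials. Evaluating at $0$ shows that the combination is convex. The polynomials are linearly independent, and each $\Theta_{c,j}$ has $\beta\le c$.
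\end{proof}

Thus, for fixed $d$ and $c$, any linear inequality that holds for the $\gamma$-vectors of edge subdivisions of $\Sigma_{d-1}$ with $\beta\le c$ holds for those of all flag homology spheres with $\beta\le c$.

Finally, suppose that $\Theta$ is itself obtained from $\Sigma_{d-1}$ by edge subdivisions and that $s\ge1$. Let $\Gamma$ be the flag complex constructed in \cite{ai}, so that $f(\Gamma)=\gamma(\Theta)$. Applying \eqref{taylor} to $\Gamma$ gives
$$\lambda_j=\sum_{F\in\Gamma,\ |F|=j}\beta^{-j}f(lk_\Gamma(F))(-1/\beta).$$
The summands are the probabilities in Shearer's distribution on the faces of $\Gamma$ \cite{sh,ss}. This is the distribution in which a given face $F$ is contained in the random face with probability $\beta^{-|F|}$. So for these spheres, $J$ is the size of a random face of Aisbett's complex. Corollary \ref{ratios} shows that $J$ exists for every flag homology sphere, whether or not there is such a complex $\Gamma$.

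\end{document}
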